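\documentclass[12pt,reqno]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{proposition}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\eps}{\varepsilon}
\newcommand{\la}{\langle}\newcommand{\ra}{\rangle}
\newcommand{\bR}{\mathbb R}\newcommand{\bZ}{\mathbb Z}
\newcommand{\bE}{\mathbb E}\newcommand{\bP}{\mathbb P}
\newcommand{\PP}{\mathbf P}\newcommand{\one}{\mathbf 1}
\newcommand{\cD}{\mathcal D}\newcommand{\cH}{\mathcal H}\newcommand{\cL}{\mathcal L}
\newcommand{\cN}{\mathcal N}\newcommand{\cO}{\mathcal O}\newcommand{\cS}{\mathcal S}
\newcommand{\cT}{\mathcal T}\newcommand{\cV}{\mathcal V}\newcommand{\cZ}{\mathcal Z}
\newcommand{\fm}{\mathfrak m}\newcommand{\ff}{\mathfrak f}\newcommand{\fS}{\mathfrak S}
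\newcommand{\fa}{\mathfrak a}
\DeclareMathOperator{\tr}{tr}\DeclareMathOperator{\dist}{dist}

\begin{document}
\title{Statistical soliton resolution for the focusing\\ Coulomb NLS in three dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the Gibbs measure of the focusing Schr\"odinger equation with Coulomb interaction (the Schr\"odinger--Newton equation) on the three-dimensional continuum torus, in the infinite volume limit. For every coupling below an explicit constant, we prove that a typical function is a single soliton on top of a massive Gaussian free field. The frequency of the soliton and the mass of the field are equal and explicit. We also find the local limit as seen from the soliton. It is Gaussian, and its covariance is given by the linearized operators, corrected by a rank one term which describes the exchange of mass with the radiation. Finally, solutions distributed according to the Gibbs measure consist of exactly one soliton and radiation for a time exponential in the volume. On bounded time windows they are the sum of a standing wave and a free wave, up to a vanishing error.
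\end{abstract}

\section{Introduction and main results}

The soliton resolution conjecture predicts that a generic solution of a focusing nonlinear Schr\"odinger equation (\textbf{NLS}) splits into solitons and a linear wave. Gibbs measures give a meaning to the word generic, and one can ask whether a sample splits in this way when the volume is large. This has been studied on lattices \cite{CK,C14,DKK,KR} and on the line \cite{Rider,TW,FHT}. In this article we answer the question for a continuum equation in dimension three, with no ultraviolet cutoff.

Let $\Lambda=(\bR/L\bZ)^3$ and $N=L^3$. Fix a coupling $g>0$ and put
\[
\eps=\sqrt{g/N},\qquad H_0=-\Delta+L^{-2}.
\]
Let $V$ be the inverse of $-\Delta$ on functions of mean zero, with $V1=0$. We consider the equation
\begin{equation}\label{eq:nls}
i\partial_tu=H_0u-\eps^2(V|u|^2)u .
\end{equation}
Let $\PP$ be the law of the complex Gaussian free field (\textbf{GFF}) with covariance $H_0^{-1}$. For $k\in\frac{2\pi}L\bZ^3$, let $\hat u(k)$ and $\rho_k(u)$ be the coefficients of $u$ and of $|u|^2$ in the orthonormal Fourier basis. The field $u$ is only a distribution, but Wick's formula shows that the series for $\rho_k$, $k\ne0$, converges in $L^2(\PP)$. So do the renormalized mass and interaction
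\[
M(u)=\sum_k\big(|\hat u(k)|^2-\bE_\PP|\hat u(k)|^2\big),\qquad
\cD(u)=\sum_{k\neq0}\frac{|\rho_k|^2-\bE_\PP|\rho_k|^2}{|k|^2}.
\]
The \textbf{focusing Coulomb Gibbs measure} is
\begin{equation}\label{eq:mu}
d\mu_L=\frac1{Z_L}\exp\Big(\frac{\eps^2}2\cD(u)\Big)\one_{M(u)\le N}\,d\PP ,
\end{equation}
and $\Psi_L$ denotes a sample from it.

The factor $1/N$ in the coupling is the scaling used in \cite{DKK,KR,TW,FHT}. Here it is also dictated by the equation. The map $u\mapsto L^{1/2}u(L\,\cdot)$ sends $\mu_L$ to the Gibbs measure on the unit torus with the \emph{fixed} coupling $g$ and the cutoff $M\le L$. Our results therefore also describe the large mass limit of a single equation on a fixed torus.

We next introduce the soliton. Let $V_\infty$ be convolution with $1/(4\pi|x|)$ on $\bR^3$. Let $Q_1$ be the positive radial ground state of $-\Delta Q_1+Q_1=(V_\infty Q_1^2)Q_1$, and let $\fm=\int Q_1^2\approx44$. Define
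\begin{equation}\label{eq:omega}
g_c=4\pi\fm,\qquad \omega=\Big(\frac{4\pi g}{g_c-g}\Big)^2,\qquad Q(x)=\omega Q_1(\sqrt\omega\,x).
\end{equation}
Then $\eps^{-1}e^{i\omega t}Q$ is a standing wave of the equation on $\bR^3$. We restrict $Q$ to the cube $[-L/2,L/2]^3$, regard it as a function on $\Lambda$, and set $\cO=\{e^{i\alpha}Q(\cdot-x):\alpha\in\bR,\ x\in\Lambda\}$. On $L^2(\bR^3)$ define
\begin{equation}\label{eq:Lpm}
\cL_-=-\Delta+\omega-V_\infty Q^2,\qquad
\cL_+f=\cL_-f-2QV_\infty(Qf)+\kappa\la Q,f\ra Q,\qquad \kappa=\frac{64\pi^2}{g_c-g}.
\end{equation}
Their kernels are spanned by $Q$ and by $\partial_1Q,\partial_2Q,\partial_3Q$ respectively (Lemma \ref{lem:hess}). We write $\cL_\pm^{-1}$ for the inverse on the orthogonal complement of the kernel, extended by zero.

The GFF has no point values, so we replace the supremum norm by the Besov norm $\|\cdot\|_*$ of $B^{-3/5}_{\infty,\infty}(\Lambda)$. A sequence of fields \textbf{converges locally} if its pairings with any finite family in $C_c^\infty(\bR^3)$ converge jointly in law.

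\begin{thm}\label{thm:main}
Fix $0<g<g_c$. Then $Z_L<\infty$, and the following hold as $L\to\infty$.
\begin{enumerate}[a.]
\item \textup{(One soliton.)} We have $N^{-1}\log Z_L\to\omega/3$. For every $\delta>0$ there is $c>0$ such that, for large $L$,
\[
\bP\big(\dist_*(\eps\Psi_L,\cO)>\delta\big)\le e^{-cN}.
\]
\item \textup{(The radiation.)} $\Psi_L$ converges locally to the complex massive GFF on $\bR^3$ with covariance $(\omega-\Delta)^{-1}$.
\item \textup{(The field seen from the soliton.)} There are deterministic functions $Q_L$ with $\|Q_L-Q\|_{H^1(\Lambda)}\to0$, and random variables $X_L\in\Lambda$, $\alpha_L\in\bR$ on an enlarged probability space, with the following property. The field
\[
\Xi_L=e^{-i\alpha_L}\Psi_L(X_L+\cdot)-\eps^{-1}Q_L
\]
satisfies $\|\Xi_L\|_*=O(\sqrt{\log L})$ in probability, and converges locally to $\Xi_++i\Xi_-$. Here $\Xi_+$ and $\Xi_-$ are independent centered real Gaussian fields with covariances $\frac12\cL_+^{-1}$ and $\frac12\cL_-^{-1}$.
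\end{enumerate}
\end{thm}

Our second result is about the dynamics. The nonlinearity of \eqref{eq:nls} is defined $\PP$-almost surely, by removing a frequency cutoff (Section \ref{sec:dyn}). A \textbf{Gibbs solution} is a random element $u$ of $C(\bR;H^{-3}(\Lambda))$ which solves \eqref{eq:nls} in integrated form and has $u(t)\sim\mu_L$ for every $t$. Their existence is discussed in Remark \ref{rem:exist}. We make no use of uniqueness.

\begin{thm}\label{thm:dyn}
Fix $0<g<g_c$, and for each $L$ let $u$ be any Gibbs solution.
\begin{enumerate}[a.]
\item For every $\delta>0$ there is $c>0$ such that, for large $L$,
\[
\bP\big(\dist_*(\eps u(t),\cO)\le\delta\ \text{ for all }|t|\le e^{cN}\big)\ge1-e^{-cN}.
\]
\item One can write $\eps u(0)=q+\varrho$, where $q\in\cO$ is a function of $u(0)$ and $\|\varrho\|_*\to0$ in probability, so that for every $T<\infty$
\[
\sup_{|t|\le T}\big\|\eps u(t)-e^{i\omega t}q-e^{-itH_0}\varrho\big\|_{H^{-3}}\longrightarrow0\quad\text{in probability.}
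\]
\end{enumerate}
\end{thm}

In item b.\ both the standing wave and the free wave have $H^{-3}$ norm of order one. The free wave is small in $\|\cdot\|_*$ only because it is spread over the whole torus. The same statement holds around any deterministic time $t_0(L)$, since $u(t_0+\cdot)$ is again a Gibbs solution.

\subsection{Heuristics behind the condensation}

The interaction in \eqref{eq:mu} is a positive quadratic form in $|u|^2$. It can therefore be generated by an auxiliary real Gaussian field $\varphi$, the Newtonian potential, with weight $\exp(-N\|\nabla\varphi\|^2/2g)$. Given $\varphi$, the field $u$ is a \textbf{spherical model} in the sense of \cite{BK}, with the Laplacian replaced by the Schr\"odinger operator $H_0-\varphi$.

Let $-E$ be the lowest eigenvalue of this operator. The spherical model condenses into the corresponding eigenfunction, and its free energy per unit volume is close to
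\[
F(E)=E+\frac{E^{3/2}}{6\pi}.
\]
The least value of $\|\nabla\varphi\|^2$ which produces the eigenvalue $-E$ is $\frac43\fm E^{3/2}$, and it is attained by the potential of a soliton. We are led to minimize
\begin{equation}\label{eq:j}
j(E)=\frac{2\fm}{3g}E^{3/2}-F(E)=\frac{2E^{3/2}}{3\sqrt\omega}-E .
\end{equation}
For $g<g_c$ the unique minimum is $j(\omega)=-\omega/3$.

The soliton has mass $Ng_c/(g_c-g)$, which exceeds the cutoff $N$. The excess is taken from the radiation, whose renormalized mass is negative and close to $-N\sqrt\omega/4\pi$. The fluctuations of this exchange give the last term in $\cL_+$. Without that term, $\cL_+$ would have a negative direction.

\subsection{Motivations: solitons and invariant measures}

Focusing Gibbs measures with a mass cutoff were introduced by Lebowitz, Rose and Speer \cite{LRS}. With a local quartic interaction they fail to exist already in dimension two \cite{BS}. There have been two responses to this.

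The first is to discretize space. This was done by Chatterjee and Kirkpatrick \cite{CK}, and by Chatterjee \cite{C14}, who formulated soliton resolution in statistical terms. Dey, Kirkpatrick and Krishnan \cite{DKK} found a scaling in which a lattice soliton and a free field share the mass. Krishnan and Ray \cite{KR} identified the local limits of that model for $d\ge3$ and power $p>4$. In the solitonic phase they obtain, along subsequences, a GFF whose mass may be random. They ask whether this mass is deterministic, and what the fluctuations near the soliton are. Items b.\ and c.\ of Theorem \ref{thm:main} answer both questions for the continuum measure \eqref{eq:mu}. We do not treat their lattice model.

The second response, suggested by Lebowitz, is to stay in the continuum and use a Hartree interaction. In dimension three, Bourgain \cite{B97} constructed the measure and its invariant flow for kernels of order $\beta>2$. Oh, Okamoto and Tolomeo \cite{OOT} showed that the Coulomb order $\beta=2$ is critical: the measure exists for weak coupling and not for strong coupling. These results concern a fixed torus and do not describe the shape of a sample. The Coulomb equation also models wave dark matter, and simulations show a solitonic core inside a halo of random waves \cite{SCB}.

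In the continuum, the coexistence of a soliton and radiation has been studied in dimension one. After work of Rider \cite{Rider} and of Tolomeo and Weber \cite{TW}, Forlano, H\"ofer and Tolomeo \cite{FHT} recently proved that above an explicit threshold one soliton coexists with an Ornstein--Uhlenbeck field. This is the closest result to items a.\ and b. Seong and Sosoe proved a central limit theorem around the soliton on the line \cite{SS}, and concentration for the $\Phi^3_2$ measure \cite{SS2}, in regimes where the soliton dominates the radiation. The fluctuations around the soliton in the coexistence regime are left open in \cite{SS}, in \cite[Remark 1.2]{FHT} and in \cite{KR}. We know of no earlier result like item c.\ in that regime, and no earlier proof of coexistence for a continuum measure in dimension three.

\subsection{Outline of the proof}

\begin{enumerate}
\item We introduce the potential $\varphi$ (Section \ref{sec:gff}) and solve the variational problem for it on a large torus (Section \ref{sec:land}).
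\item We bound the partition function of the spherical model by a regularized determinant. Borell's inequality then shows that $\varphi$ is close to the potential of a soliton (Section \ref{sec:temper}). No constant is lost here, so we reach every $g<g_c$.
\item Near that potential, the condensate can be integrated out exactly (Section \ref{sec:sph}). The expansion of the determinant needs care because the Coulomb tail of the soliton is not square integrable.
\item Laplace's method, modulo translations, shows that $\varphi$ is asymptotically Gaussian in total variation. Theorem \ref{thm:main} follows (Section \ref{sec:proof}).
\item The nonlinearity of \eqref{eq:nls} is the conditional expectation of $\varphi u$ given $u$. This turns the static estimates into Theorem \ref{thm:dyn} (Section \ref{sec:dyn}).
\end{enumerate}
Several of the tools are classical. Step 1 uses the Hubbard--Stratonovich transformation; see \cite{FKSS} for its use in Hartree field theories. Comparing the Pekar functional on a large torus with the one on $\bR^3$, in terms of the potential, is an idea from polaron theory, and Section \ref{sec:land} is close in spirit to \cite{FS}. Step 4 follows the Laplace method for Gaussian measures \cite{ER,BA}.

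\subsection{Summary of notations}

\begin{enumerate}
\item Constants may depend on $g$, but not on $L$ or on the cutoff $n$ introduced below. The number $L$ is always large.
\item $\|\cdot\|$ is the $L^2$ norm of a function, or the operator norm. Schatten norms are $\|\cdot\|_{\fS_p}$. We refer to \cite{Simon} for these and for ${\det}_2$.
\item $\tau_xf=f(\cdot-x)$, and $\Pi_n$ projects onto the frequencies $|k|\le n$. With smooth Littlewood--Paley blocks $\Delta_j$, $j\ge0$, we set $\|f\|_{C^\sigma}=\sup_j2^{\sigma j}\|\Delta_jf\|_\infty$. Thus $\|\cdot\|_*=\|\cdot\|_{C^{-3/5}}$.
\item ``$f_L\to f$ in $L^p$'' means that $f_L$, viewed on $[-L/2,L/2]^3$ and extended by zero, converges in $L^p(\bR^3)$.
\item $D(\rho)=\la\rho,V\rho\ra$ and $D_\infty(\rho)=\la\rho,V_\infty\rho\ra$. Also $s=\|Q\|^2=\fm\sqrt\omega$, $\psi_*=Q/\sqrt s$ and $\varphi_*=V_\infty Q^2$. By \eqref{eq:omega}, $s=gF'(\omega)$ and $\kappa=2/(gF''(\omega))$.
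\item $E(\varphi)$ is minus the lowest eigenvalue of $H_0-\varphi$, and $\psi_\varphi$ is the positive normalized eigenfunction. $R_\varphi$ is the inverse of $H_0-\varphi+E(\varphi)$ on $\psi_\varphi^\perp$, extended by zero.
\end{enumerate}

\section{GFF preliminaries}\label{sec:gff}

\subsection{Rough potentials}

For $\lambda\ge0$ and real $\zeta$, let $h_k=|k|^2+L^{-2}$ and
\[
G_\lambda=(H_0+\lambda)^{-1},\qquad A_\lambda(\zeta)=G_\lambda^{1/2}\zeta G_\lambda^{1/2},\qquad
\chi_\lambda(k)=\frac1N\sum_{k'}\frac1{(h_{k'}+\lambda)(h_{k'+k}+\lambda)} .
\]
Note that $\bE_\PP|\rho_k|^2=\chi_0(k)$.

\begin{lemma}\label{lem:schatten}
Fix $\lambda_0>0$. The following hold uniformly in $\lambda\ge\lambda_0$.
\begin{enumerate}[(i)]
\item $\|A_\lambda(\zeta)\|_{\fS_2}^2=\sum_k\chi_\lambda(k)|\hat\zeta(k)|^2$. Moreover $\chi_\lambda(k)\lesssim\la k\ra^{-1}$, $0\le-\partial_\lambda\chi_\lambda(k)\lesssim\la k\ra^{-2}$, and $\|G_\lambda\zeta G_\lambda^{1/2}\|_{\fS_2}\lesssim\|\zeta\|_{H^{-1}}$.
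\item $\|A_\lambda(\zeta)\|\lesssim\|\zeta\|_*$, $\|A_\lambda(\zeta)\|_{\fS_3}\lesssim L\|\zeta\|_*$, $\|\zeta\|_{H^{-1}}^2\lesssim N\|\zeta\|_*^2$ and $\|\zeta\|_*\lesssim\|\zeta\|_6$.
\item If a centered Gaussian field $\eta$ has covariance at most $CV$ or $CG_1$, then $\bP(\|\eta\|_*>t)\le e^{-ct^2}$ for $t\ge C'\sqrt{\log L}$.
\end{enumerate}
\end{lemma}

\begin{proof}
For (i), compute in the Fourier basis and compare the sums with integrals. The square of the last norm equals $-\frac12\sum_k\partial_\lambda\chi_\lambda(k)|\hat\zeta(k)|^2$.

For (ii), let $\zeta_j=\Delta_j\zeta$. If $j\ge1$, then $\zeta_j$ is the divergence of a vector field bounded by $C2^{-j}\|\zeta_j\|_\infty$. Integration by parts gives $\|A_\lambda(\zeta_j)\|\lesssim2^{-j}\|\zeta_j\|_\infty$, which is also clear for $j=0$. By (i), $\|A_\lambda(\zeta_j)\|_{\fS_2}\lesssim2^{-j/2}\sqrt N\|\zeta_j\|_\infty$. Since $\|A\|_{\fS_3}^3\le\|A\|_{\fS_2}^2\|A\|$, we get $\|A_\lambda(\zeta_j)\|_{\fS_3}\lesssim L2^{-2j/3}\|\zeta_j\|_\infty$. Now sum over $j$, using $3/5<2/3$. The last two bounds follow from Bernstein's inequalities.

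For (iii), $\Delta_j\eta(x)$ has variance $O(2^j)$. The supremum over $x$ is controlled by a net of $O((2^jL)^3)$ points, so $\bE\|\Delta_j\eta\|_\infty\lesssim2^{j/2}\sqrt{j+\log L}$. Sum over $j$ and apply Gaussian concentration.
\end{proof}

\subsection{Changing the covariance}

Define
\[
w_L(\lambda)=\frac1N\sum_k\Big(\frac\lambda{h_k}-\log\Big(1+\frac\lambda{h_k}\Big)\Big),\qquad F_L(\lambda)=\lambda+w_L(\lambda).
\]
Then $w_L'(\lambda)$ is the diagonal value of the kernel of $G_0-G_\lambda$, and $w_L''(\lambda)=N^{-1}\tr G_\lambda^2$. Writing these kernels as periodized Yukawa kernels, we find
\begin{equation}\label{eq:FL}
|F_L'(\lambda)-F'(\lambda)|\le C/L\quad(\lambda\ge0),\qquad F_L\to F\ \text{ in }C^3_{\rm loc}(0,\infty).
\end{equation}
Let $\PP_C$ denote the centered complex Gaussian law with covariance $C$, and put
\[
\ff(b)=-\log(1-b)-b-b^2/2 .
\]

\begin{lemma}\label{lem:change}
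Let $\varphi$ be a real trigonometric polynomial of mean zero. Let $\psi$ be a smooth function, possibly zero, and let $\lambda\ge0$. Put $W=\varphi-|\psi\ra\la\psi|$ and $B=G_\lambda^{1/2}WG_\lambda^{1/2}$. If $K=H_0+\lambda-W>0$, then
\[
e^{\la u,Wu\ra-\lambda M(u)}\,d\PP=\exp\Big(Nw_L(\lambda)-\la\psi,G_\lambda\psi\ra+\tfrac12\tr B^2+\tr\ff(B)\Big)\,d\PP_{K^{-1}} .
\]
\end{lemma}

\begin{proof}
On the range of $\Pi_m$ this is the formula for a Gaussian integral. Indeed $\det(1-B)^{-1}=e^{\tr B}{\det}_2(1-B)^{-1}$, and $\varphi$ has zero diagonal in the Fourier basis. Since $B$ is Hilbert--Schmidt, we may let $m\to\infty$.
\end{proof}

\subsection{The auxiliary potential}

Let $\cH_n$ be the space of real trigonometric polynomials with frequencies $0<|k|\le n$, with the norm $\|\nabla\varphi\|$. Let $\gamma$ be the Gaussian law on $\cH_n$ with density proportional to $\exp(-\|\nabla\varphi\|^2/2\eps^2)$. Let $\cD_n$ be the part $|k|\le n$ of $\cD$, and put $c_n=\frac{\eps^2}2\sum_{0<|k|\le n}\chi_0(k)|k|^{-2}$. Then
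\[
e^{\eps^2\cD_n(u)/2}=\int e^{\la\varphi,|u|^2\ra-c_n}\,\gamma(d\varphi).
\]
Hence the measure $\mu_{L,n}$, defined by \eqref{eq:mu} with $\cD_n$ in place of $\cD$, is the $u$-marginal of the \textbf{joint law} proportional to
\begin{equation}\label{eq:joint}
e^{\la\varphi,|u|^2\ra-c_n}\one_{M(u)\le N}\,\PP(du)\gamma(d\varphi).
\end{equation}
Its $\varphi$-marginal is proportional to $\cZ(\varphi)\gamma(d\varphi)$, where
\[
\cZ(\varphi)=\int e^{\la\varphi,|u|^2\ra-c_n}\one_{M(u)\le N}\,\PP(du).
\]
The divergent part of the determinant will be carried by
\[
\cT_\lambda(\varphi)=\sum_{0<|k|\le n}\chi_\lambda(k)\Big(|\hat\varphi(k)|^2-\frac{\eps^2}{|k|^2}\Big).
\]
Up to a constant, $\eta\mapsto\cT_\lambda(\eps\eta)$ is a quadratic form on $\cH_n$ with eigenvalues $\eps^2\chi_\lambda(k)|k|^{-2}$. We have $\sum_{k\neq0}|k|^{-4}\lesssim L^4$. Therefore, for $\lambda\ge\lambda_0$,
\begin{equation}\label{eq:HS}
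\text{this form has Hilbert--Schmidt norm }O(1/L),\text{ uniformly in }n.
\end{equation}
In particular $\int e^{p\cT_\lambda}d\gamma\to1$ for every fixed $p\in\bR$.

\section{Free energy landscape}\label{sec:land}

We use the following known facts about the soliton.

\begin{thm}[Lieb \cite{Lieb}, Lions \cite{Lions}, Lenzmann \cite{Len}]\label{thm:known}
On $\bR^3$ the following hold.
\begin{enumerate}[(i)]
\item $Q$ is smooth and decays exponentially, together with its derivatives. The minimum of $\|\nabla f\|^2-\frac s2D_\infty(|f|^2)$ over $\|f\|=1$ is $-\omega/3$. Every nonnegative minimizing sequence converges to $\psi_*$ in $H^1$, after translations.
\item The kernel of $\cL_0f:=\cL_-f-2QV_\infty(Qf)$ in $L^2$ is spanned by $\partial_1Q,\partial_2Q,\partial_3Q$.
\end{enumerate}
\end{thm}

By scaling, (i) gives $D_\infty(Q^2)=\frac43\fm\omega^{3/2}$ and the sharp inequality
\begin{equation}\label{eq:GN}
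D_\infty(|f|^2)\le\frac4{\sqrt3\,\fm}\|\nabla f\|\,\|f\|^3 .
\end{equation}

\subsection{The minimizer on the torus}

\begin{lemma}\label{lem:transfer}
The following hold as $L\to\infty$, with errors uniform in $f$ and $h$.
\begin{enumerate}[(i)]
\item If $\rho_L\to\rho$ in $L^{6/5}$, then $V\rho_L\to V_\infty\rho$ in $L^6$ and $D(\rho_L)\to D_\infty(\rho)$.
\item Let $f\in H^1(\Lambda)$ with $\|f\|=1$. There are a translate $f'$ of $f$ and a cutoff $0\le\theta\le1$, supported inside the cube, such that $\tilde f=\theta f'\in H^1(\bR^3)$ satisfies
\[
\|\tilde f\|=1-o(1),\quad \|\nabla\tilde f\|\le\|\nabla f\|+o(1),\quad D(|f|^2)\le D_\infty(|\tilde f|^2)+o(1)(1+\|\nabla f\|).
\]
\item For real $h\in H^1(\Lambda)$ of mean zero, $E(h)\le(1+o(1))\big(3\|\nabla h\|^2/4\fm\big)^{2/3}+o(1)$.
\end{enumerate}
\end{lemma}

\begin{proof}
By scaling, the kernel of $V$ differs from $1/(4\pi|x|)$ by $O(1/L)$ on the cube. Also, the Sobolev inequality $\|h\|_6\lesssim\|\nabla h\|$ holds for mean zero functions, uniformly in $L$. The first fact gives (i) for a fixed $\rho\in C_c^\infty$, and the second gives the general case by density.

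For (ii), let $\theta$ vanish within distance $\sqrt L$ of the boundary of the cube and equal one beyond distance $2\sqrt L$, with $|\nabla\theta|\lesssim L^{-1/2}$. Averaging over translations, we find $f'$ such that $\sigma=(1-\theta^2)|f'|^2$ has $\|\sigma\|_1\lesssim L^{-1/2}$. Hardy's inequality gives $\|V|f|^2\|_\infty\lesssim1+\|\nabla f\|$. Hence
\[
D(|f|^2)-D(|\tilde f|^2)\le2\la\sigma,V|f'|^2\ra\lesssim L^{-1/2}(1+\|\nabla f\|).
\]
For $x,y$ in the support of $\theta$, the kernel of $V$ is at most $1/(4\pi|x-y|)+CL^{-1/2}$. This proves (ii).

For (iii), combine (ii) and \eqref{eq:GN} with $E(h)\le\sup_{\|f\|=1}\big(\|\nabla h\|D(|f|^2)^{1/2}-\|\nabla f\|^2\big)$, and maximize over the value of $\|\nabla f\|$.
\end{proof}

Define the free energy functional
\[
J_L(h)=\frac{\|\nabla h\|^2}{2g}-F_L(E(h)_+).
\]
By Lemma \ref{lem:transfer}(iii) and \eqref{eq:FL}, the quadratic growth of the second term is at most $(1+o(1))\|\nabla h\|^2/2g_c$. Since $g<g_c$, it follows that
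\begin{equation}\label{eq:coer}
J_L(h)\ge c_0\|\nabla h\|^2-C .
\end{equation}
In the rest of this section $n=n(L)\ge L$ is arbitrary. Let $\varphi_L$ minimize $J_L$ on $\cH_n$, and write $E_L,\psi_L,R_L$ for $E(\varphi_L),\psi_{\varphi_L},R_{\varphi_L}$. Let
\[
\cN_r=\{\varphi\in\cH_n:\|\varphi-\tau_x\varphi_L\|_*<r\text{ for some }x\}.
\]

\begin{proposition}\label{prop:min}
We have $J_L(\varphi_L)\to-\omega/3$ and $E_L\to\omega$. After translating $\varphi_L$, we have $\psi_L\to\psi_*$ in $L^2$ and $\varphi_L\to\varphi_*$ in $L^6$. For each $r>0$ there is $c>0$ such that $J_L\ge-\omega/3+c$ on $\cH_n\setminus\cN_r$ for large $L$.
\end{proposition}

\begin{proof}
Let $h=\Pi_nVQ^2$. Then $\|\nabla h\|^2\to\frac43\fm\omega^{3/2}$, and testing with $\psi_*$ gives $E(h)\ge\omega-o(1)$. So $\limsup J_L(\varphi_L)\le-\omega/3$.

Now let $h_L\in\cH_n$ be any sequence with $\limsup J_L(h_L)\le-\omega/3$. It is bounded by \eqref{eq:coer}. Lemma \ref{lem:transfer}(iii) gives $J_L(h_L)\ge j(E(h_L)_+)-o(1)$, with $j$ as in \eqref{eq:j}. Therefore
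\[
J_L(h_L)\to-\omega/3,\qquad E(h_L)\to\omega,\qquad \|\nabla h_L\|^2\to\tfrac43\fm\omega^{3/2}.
\]
With $f=\psi_{h_L}$, completing the square gives
\[
\frac{\|\nabla h_L\|^2}{2s}-E(h_L)=\frac{\|\nabla(h_L-sVf^2)\|^2}{2s}+\Big(\la f,H_0f\ra-\frac s2D(f^2)\Big).
\]
The left side tends to $-\omega/3$. By Lemma \ref{lem:transfer}(ii) and Theorem \ref{thm:known}(i), $\|\nabla f\|$ is bounded and the last bracket is at least $-\omega/3-o(1)$. Hence the square tends to zero, and $\tilde f/\|\tilde f\|$ is a minimizing sequence.

After a translation, then, $f\to\psi_*$ in $L^2$. Since $f$ is bounded in $L^6$, also $f^2\to\psi_*^2$ in $L^{6/5}$. Thus $\|\nabla(h_L-VQ^2)\|\to0$. This applies to $\varphi_L$ as well, and $\|\cdot\|_*\lesssim\|\nabla\cdot\|$ on $\cH_n$. All the assertions follow.
\end{proof}

We fix this translate of $\varphi_L$. Put $s_L=gF_L'(E_L)$, so that $s_L\to s$, and let $Q_L=\sqrt{s_L}\,\psi_L$. The Euler--Lagrange and eigenvalue equations are
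\begin{equation}\label{eq:EL}
\varphi_L=\Pi_nVQ_L^2,\qquad (H_0+E_L)Q_L=\varphi_LQ_L .
\end{equation}
Using these two equations alternately shows that $Q_L$ and $\nabla\varphi_L$ are bounded in every $H^m(\Lambda)$. By interpolation, all derivatives of $Q_L$ converge in $L^2$ to those of $Q$. Lemma \ref{lem:schatten}(ii) and the Leibniz rule give, for each multi-index $\beta$,
\begin{equation}\label{eq:pair}
|\la\zeta,\partial^\beta Q_L^2\ra|\lesssim\|\zeta\|_* .
\end{equation}

\begin{lemma}\label{lem:pert}
Let $K_\varphi=H_0-\varphi+E(\varphi)+|\psi_\varphi\ra\la\psi_\varphi|$.
\begin{enumerate}[(i)]
\item $\|\varphi_L\|^2\lesssim L$, and $\|A_\lambda(\varphi_L)\|_{\fS_3}\lesssim\log L$ for $\lambda\ge\lambda_0$.
\item There is $r_0>0$ with the following property. If $\varphi=\varphi_L+\zeta$ and $\|\zeta\|_*\le r_0$, then $c(H_0+1)\le K_\varphi\le C(H_0+1)$, $\|R_\varphi-R_L\|\lesssim\|\zeta\|_*$, and
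\begin{align*}
E(\varphi)&=E_L+\la\zeta,\psi_L^2\ra+\la\zeta\psi_L,R_L\zeta\psi_L\ra+O(\|\zeta\|_*^3),\\
\psi_\varphi&=\psi_L+R_L(\zeta\psi_L)+O(\|\zeta\|_*^2)\quad\text{in }H^1 .
\end{align*}
\item If $f_L\to f$ in $L^2$, then $R_Lf_L\to\cL_-^{-1}f$ in $L^2$. If $f\in C_c^\infty$ and $\dist(x_L,0)\to\infty$ in $\Lambda$, then $\la\tau_{x_L}f,R_L\tau_{x_L}f\ra\to\la f,(\omega-\Delta)^{-1}f\ra$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) By \eqref{eq:EL}, $|\hat\varphi_L(k)|\lesssim N^{-1/2}|k|^{-2}$. This gives the first bound. For dyadic $\ell\le1$, the part of $\varphi_L$ with $|k|\asymp\ell$ has supremum $O(\ell)$ and squared $L^2$ norm $O(1/\ell)$. It thus contributes $O(1)$ to the $\fS_3$ norm, and there are $O(\log L)$ such parts. The part with $|k|\ge1$ is bounded in $L^2$ and contributes $O(1)$.

(ii) First take $\zeta=0$. Suppose that $\|f_L\|_{H^1}=1$ and $\la f_L,K_{\varphi_L}f_L\ra\to0$. Pass to a weak limit $f\in H^1(\bR^3)$. Since $\varphi_L\to\varphi_*$ in $L^6$ and $\psi_L\to\psi_*$ in $L^2$, the potential term and the rank one term converge. So $\la f,K_*f\ra\le0$, where $K_*=\cL_-+|\psi_*\ra\la\psi_*|$.

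The positive function $Q$ is the ground state of $\cL_-$, whose essential spectrum starts at $\omega$. Hence $K_*\ge c$ and $f=0$. But then $\la f_L,(H_0+E_L)f_L\ra\to0$, a contradiction.

By Lemma \ref{lem:schatten}(ii), multiplication by $\zeta$ maps $H^1$ to $H^{-1}$ with norm $O(\|\zeta\|_*)$. The remaining claims are analytic perturbation theory for forms \cite[Chapter VII]{Kato}, with a gap that is uniform in $L$.

(iii) For $y\in C_c^\infty$ we have $K_{\varphi_L}y\to K_*y$ and $\tau_{-x_L}K_{\varphi_L}\tau_{x_L}y\to(\omega-\Delta)y$ in $L^2$. The inverses are uniformly bounded and $C_c^\infty$ is a core for both limits, so the inverses converge strongly. Finally, $R_L=K_{\varphi_L}^{-1}-|\psi_L\ra\la\psi_L|$.
\end{proof}

\subsection{The Hessian}

Define
\[
S_L=R_L+\frac{gF_L''(E_L)}{2s_L}|\psi_L\ra\la\psi_L|,\qquad
\fa_L(\eta)=\|\nabla\eta\|^2-2\la Q_L\eta,S_LQ_L\eta\ra .
\]
By Lemma \ref{lem:pert}(ii) and \eqref{eq:EL}, for $\eta\in\cH_n$ with $\eps\|\eta\|_*\le r_0$,
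\begin{equation}\label{eq:taylor}
NJ_L(\varphi_L+\eps\eta)=NJ_L(\varphi_L)+\tfrac12\fa_L(\eta)+O(\eps\|\eta\|_*^3).
\end{equation}
The operators $S_L$ converge, in the sense of Lemma \ref{lem:pert}(iii), to
\[
S=\cL_-^{-1}+(\kappa s)^{-1}|\psi_*\ra\la\psi_*|=(\cL_-+\kappa|Q\ra\la Q|)^{-1}.
\]
Let $\fa(\eta)=\|\nabla\eta\|^2-2\la Q\eta,SQ\eta\ra$ on $\dot H^1(\bR^3)$. We use the same letters for the associated bilinear forms. The translation modes are removed by passing to the slices
\begin{align*}
\cS_L&=\{\eta\in\cH_n:\la\eta,\partial_jQ_L^2\ra=0,\ j=1,2,3\},\\
\cS&=\{\eta\in\dot H^1(\bR^3):\la\eta,\partial_jQ^2\ra=0,\ j=1,2,3\}.
\end{align*}
By \eqref{eq:EL}, these are the orthogonal complements of the $\partial_j\varphi_L$ and of the $\partial_j\varphi_*$.

We record two facts about passing to the limit.
\begin{enumerate}
\item[(W1)] A bounded sequence $h_L\in\cH_n$ has a subsequence which converges weakly in $L^6$, with gradients converging weakly in $L^2$, to some $h\in\dot H^1(\bR^3)$. By Rellich's theorem and the convergence of $Q_L$ in $L^3$, we have $Q_Lh_L\to Qh$ in $L^2$.
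\item[(W2)] For $h\in C_c^\infty$, the function $h^L=\Pi_n(h-N^{-1}\int h)\in\cH_n$ is bounded in $L^2$. It tends to $h$ in $L^6$, and its gradient tends to $\nabla h$ in $L^2$. By density and orthogonal projection, every element of $\cS$ is a limit, in this last sense, of elements of $\cS_L$.
\end{enumerate}

\begin{lemma}\label{lem:hess}
The operator $\cL_+$ is Fredholm and its kernel is spanned by the $\partial_jQ$. There is $c>0$ such that $\fa_L(\eta)\ge c\|\nabla\eta\|^2$ on $\cS_L$ for large $L$. The same bound holds for $\fa$ on $\cS$.
\end{lemma}

\begin{proof}
$\cL_+$ is a relatively compact perturbation of $\omega-\Delta$. Let $\dot Q$ be the derivative of $\omega Q_1(\sqrt\omega\,\cdot)$ with respect to $\omega$. Then $\cL_0\dot Q=-Q$, and $\kappa\la Q,\dot Q\ra=\kappa\fm/(4\sqrt\omega)=g_c/g$. If $\cL_+f=0$, pairing with $\dot Q$ gives
\[
(g_c/g-1)\la Q,f\ra=0 .
\]
So $\cL_0f=0$, and Theorem \ref{thm:known}(ii) identifies the kernel.

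Minimality gives $\fa_L\ge0$, and then $\fa\ge0$ by (W2). Suppose that $\eta_L\in\cS_L$, $\|\nabla\eta_L\|=1$ and $\fa_L(\eta_L)\to0$. By (W1) there is a weak limit $\eta\in\cS$ with $2\la Q\eta,SQ\eta\ra=1\ge\|\nabla\eta\|^2$. Thus $\eta\neq0$ and $\fa(\eta)=0$, so that $-\Delta\eta=2QS(Q\eta)$.

Put $f=S(Q\eta)$. Then $\eta=2V_\infty(Qf)$ and $\cL_+f=0$. Hence $f$ is a combination of the $\partial_jQ$, and $\eta$ is the same combination of the $\partial_j\varphi_*$. This contradicts $\eta\in\cS\setminus\{0\}$. The bound for $\fa$ follows from (W2).
\end{proof}

\section{Estimates on the spherical model}

\subsection{Tempering the potential}\label{sec:temper}

\begin{proposition}\label{prop:temper}
Fix $\beta\in\bR$, $c_1\in(0,1/2g)$ and $\delta'>0$. The following holds for large $L$, uniformly in $n$. Let $\mathcal A\subset\cH_n$ be a Borel set. Suppose that $J_L(h)\ge-\beta+c_1\|\nabla h\|^2$ for every $h\in\cH_n$ within $\|\cdot\|_*$-distance $L^{-4/3}$ of $\mathcal A$. Then
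\[
\int_{\mathcal A}\cZ\,d\gamma\le e^{N(\beta+\delta')}.
\]
\end{proposition}

\begin{proof}
The ball $\{\|\varphi_0\|_*\le L^{-4/3}\}$ in $\cH_n$ has $\gamma$-measure at least $1/2$, by Lemma \ref{lem:schatten}(iii). Write $\varphi=\varphi_0+h$, with $\varphi_0$ in this ball and $d=\|\nabla h\|$ as small as possible. Borell's inequality \cite{Borell} gives $\gamma(d>t)\le e^{-t^2/2\eps^2}$. Consequently
\begin{equation}\label{eq:borell}
\int e^{\vartheta d^2/2\eps^2}d\gamma\le(1-\vartheta)^{-1}\qquad(0<\vartheta<1).
\end{equation}

Fix $\delta\in(0,1/4)$ and let $\lambda=E((1+\delta)\varphi)_++\delta$. Then $A=A_\lambda(\varphi)$ satisfies $A\le(1+\delta)^{-1}$. Apply Lemma \ref{lem:change} with $\psi=0$, and use $e^{\lambda M}\le e^{\lambda N}$. This yields
\[
\log\cZ(\varphi)\le NF_L(\lambda)+\big(\tfrac12\tr A^2-c_n\big)+\tr\ff(A).
\]
We bound the three terms in turn.

For the first, $\varphi_0\le CL^{-4/3}(H_0+1)$ as forms. Therefore $E((1+\delta)\varphi)\le E((1+t)h)_++o(1)$ for some $t\in[0,2\delta]$. By convexity, $E((1+t)h)\le(1-t)E(h)+tE(2h)$. Lemma \ref{lem:transfer}(iii) now gives $\lambda\le E(h)_++C\delta(1+d^{4/3})$. By \eqref{eq:FL},
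\[
F_L(\lambda)\le F_L(E(h)_+)+C\delta(1+d^2),
\]
where $C$ does not depend on $\delta$.

The second term is at most $\frac12\cT_\delta(\varphi)$, because $\chi_\lambda\le\chi_\delta\le\chi_0$.

For the third, $\ff(b)\le C_\delta\min(|b|^3,b^2)$ when $b\le(1+\delta)^{-1}$. The singular value inequality $s_{2i-1}(A'+A'')\le s_i(A')+s_i(A'')$ and Lemma \ref{lem:schatten} give
\[
\tr\ff(A)\le C_\delta\big(\|A_\lambda(\varphi_0)\|_{\fS_3}^3+\|A_\lambda(h)\|_{\fS_2}^2\big)\le C_\delta'(1+L^2d^2).
\]
We used the Poincar\'e inequality $\|h\|\lesssim Ld$. For large $L$, this bound is less than $\delta N(1+d^2)$.

Altogether,
\[
\log\cZ(\varphi)\le\frac{d^2}{2\eps^2}-NJ_L(h)+C\delta N(1+d^2)+\tfrac12\cT_\delta(\varphi).
\]
Choose $\delta$ so that $C\delta\le\min(c_1,\delta')/2$. On $\mathcal A$, the right side is then at most
\[
N(\beta+\delta'/2)+(1-gc_1)\frac{d^2}{2\eps^2}+\tfrac12\cT_\delta(\varphi).
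\]
H\"older's inequality, \eqref{eq:borell} and \eqref{eq:HS} complete the proof.
\end{proof}

We draw two consequences. The first is the construction of $\mu_L$. By \eqref{eq:coer}, the proposition gives $\int\cZ\,d\gamma\le e^{CN}$, uniformly in $n$. We may apply this at a slightly larger coupling, still below $g_c$. Then for some $q_0>1$ the densities $e^{\eps^2\cD_n/2}\one_{M\le N}$ converge in $L^{q_0}(\PP)$ as $n\to\infty$. By the scaling to the unit torus, $Z_L$ is nondecreasing in $L$. So $Z_L<\infty$ for all $L$, and
\begin{equation}\label{eq:Lq}
\|d\mu_L/d\PP\|_{L^{q_0}(\PP)}\le e^{CN}.
\end{equation}

\emph{From now on, $n=n(L)\ge L$ is so large that the densities of $\mu_{L,n}$ and $\mu_L$ differ by at most $e^{-N^2}$ in $L^{q_0}(\PP)$, and the two normalizing constants differ by a factor of at most $2$.} It is then enough to prove Theorem \ref{thm:main} for $u$ under the joint law \eqref{eq:joint}.

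For the second consequence, take convex combinations of \eqref{eq:coer} with the bounds of Proposition \ref{prop:min}, using $r/2$ in place of $r$. The hypothesis of Proposition \ref{prop:temper} then holds on $\cH_n$ for any $\beta>\omega/3$, and on $\cH_n\setminus\cN_r$ for some $\beta<\omega/3$. Hence
\begin{equation}\label{eq:upper}
\int\cZ\,d\gamma\le e^{N(\omega/3+o(1))},\qquad \int_{\cN_r^c}\cZ\,d\gamma\le e^{N(\omega/3-c(r))}.
\end{equation}

\subsection{The spherical model near the soliton}\label{sec:sph}

Given $\varphi$, let $z=\la\psi_\varphi,u\ra$ and $\alpha=\arg z$. Define $v$ and $y$ by
\begin{equation}\label{eq:dec}
u=e^{i\alpha}\big(|z|\psi_\varphi+v\big),\qquad y=N-M(u).
\end{equation}
Then $|z|^2=N-M(v)-y$. Define $\sigma_L$ by $\hat\sigma_L=\chi_{E_L}\hat\varphi_L$. By Lemma \ref{lem:pert}(i), $\|\sigma_L\|\lesssim L^{1/2}$.

\begin{proposition}\label{prop:sph}
If $r_0$ is small enough, the following hold for $\varphi=\varphi_L+\zeta\in\cH_n$ with $\|\zeta\|_*\le r_0$. Write $E=E(\varphi)$.
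\begin{enumerate}[(i)]
\item Under $\PP_{R_\varphi}$ we have $\bP(|M(v)-\bE M(v)|>\delta N)\le e^{-c_\delta N}$, and
\[
|\bE M(v)+Nw_L'(E)|+\|R_\varphi-G_E\|_{\fS_2}^2\lesssim L+N\|\zeta\|_*^2 .
\]
\item Given $\varphi$, the law of $(\alpha,v,y)$ is within $e^{-cN}$, in total variation, of the product of the uniform law, $\PP_{R_\varphi}$, and the exponential law of rate $E$. The law of $v$ is at most $2\PP_{R_\varphi}$.
\item There is a constant $C_L=O(L^2)$, not depending on $\zeta$, such that
\[
\log\cZ(\varphi)=NF_L(E)+C_L+\la\sigma_L,\zeta\ra+\tfrac12\cT_{E_L}(\zeta)+O\big(L(\log L)^2\|\zeta\|_*+N\|\zeta\|_*^3+e^{-cN}\big).
\]
\end{enumerate}
\end{proposition}

\begin{proof}
Let $\psi=\psi_\varphi$, $G=G_E$ and $B=G^{1/2}(\varphi-|\psi\ra\la\psi|)G^{1/2}$. By Lemma \ref{lem:pert}(ii), $-C\le B\le1-c$. By Lemmas \ref{lem:schatten} and \ref{lem:pert}(i),
\begin{equation}\label{eq:Hm1}
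\|BG^{1/2}\|_{\fS_2}^2\lesssim1+\|\varphi\|_{H^{-1}}^2\lesssim L+N\|\zeta\|_*^2 .
\end{equation}

(i) We have
\[
R_\varphi+|\psi\ra\la\psi|=K_\varphi^{-1}=G+G^{1/2}BG^{1/2}+G^{1/2}B(1-B)^{-1}BG^{1/2}.
\]
The Fourier diagonal of the second term on the right sums to $-\|G\psi\|^2$. The trace of the third term is bounded by a constant times \eqref{eq:Hm1}. Since $\tr(G-G_0)=-Nw_L'(E)$, the displayed estimate follows.

In an eigenbasis of $R_\varphi$,
\begin{equation}\label{eq:chi2}
M(v)-\bE M(v)=\sum_i\lambda_i(|\mathsf g_i|^2-1),
\end{equation}
with independent standard complex Gaussians $\mathsf g_i$, $\lambda_i\le C$ and $\sum\lambda_i^2\lesssim N$. Bernstein's inequality gives the tail bound. For small $r_0$ we also have $\bE M(v)\le0$, so $M(v)\le N/2$ with probability at least $1-e^{-cN}$.

(ii) Apply Lemma \ref{lem:change} with $\lambda=E$. Under $\PP_{K_\varphi^{-1}}$, the variable $z$ is a standard complex Gaussian, independent of $v\sim\PP_{R_\varphi}$. Its density cancels the factor $e^{|z|^2}$ coming from the rank one term. Hence the measure $e^{\la\varphi,|u|^2\ra}\one_{M\le N}\,d\PP$ equals
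\[
\exp\Big(NF_L(E)-\la\psi,G\psi\ra+\tfrac12\tr B^2+\tr\ff(B)\Big)\,
e^{-Ey}\one_{0\le y\le N-M(v)}\,dy\,\frac{d\alpha}{2\pi}\,\PP_{R_\varphi}(dv).
\]
By (i), dropping the constraint $y\le N-M(v)$ costs $O(e^{-cN})$. This proves (ii). It also shows that
\[
\log\cZ(\varphi)=NF_L(E)-\log E-\la\psi,G\psi\ra+\tfrac12\tr B^2-c_n+\tr\ff(B)+O(e^{-cN}).
\]

(iii) The quantities $\log E$, $\la\psi,G\psi\ra$ and $\tr B^2-\tr A_E(\varphi)^2$ differ from their bounded values at $\zeta=0$ by $O(\|\zeta\|_*)$.

Let $B_L$ be the value of $B$ at $\zeta=0$. Then $\|B_L\|_{\fS_3}\lesssim\log L$ and $\|B-B_L\|_{\fS_3}\lesssim L\|\zeta\|_*$. On $[-C,1-c]$ we have $|\ff'(b)|\lesssim b^2$. Differentiating along the segment from $B_L$ to $B$ and using H\"older's inequality, we get
\[
|\tr\ff(B)-\tr\ff(B_L)|\lesssim L\|\zeta\|_*\big((\log L)^2+L^2\|\zeta\|_*^2\big).
\]
By Lemma \ref{lem:schatten}(i) and \eqref{eq:Hm1}, replacing $\tr A_E(\varphi)^2$ by $\tr A_{E_L}(\varphi)^2$ costs $O(L\|\zeta\|_*+N\|\zeta\|_*^3)$. Finally, we have the identity
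\[
\tfrac12\tr A_{E_L}(\varphi)^2-c_n=\tfrac12\tr A_{E_L}(\varphi_L)^2+\la\sigma_L,\zeta\ra+\tfrac12\cT_{E_L}(\zeta)-\frac{\eps^2}2\sum_{0<|k|\le n}\frac{\chi_0(k)-\chi_{E_L}(k)}{|k|^2}.
\]
The first term on the right is $O(L)$. The last is $O(L^2)$, because $0\le-\partial_\lambda\chi_\lambda(k)\lesssim L/h_k$ for all $\lambda\ge0$. We collect the terms that do not depend on $\zeta$ into $C_L$.
\end{proof}

\section{Proof of Theorem \ref{thm:main}}\label{sec:proof}

\subsection{Concentration on one soliton}\label{sec:conc}

\begin{proof}[Proof of item a]
Let $\eta$ be a standard Gaussian vector in $\cH_n$. Shifting $\gamma$ by $\varphi_L$ gives
\[
\int\cZ\,d\gamma=\bE\Big[\cZ(\varphi_L+\eps\eta)\exp\Big(-\frac{\|\nabla\varphi_L\|^2}{2\eps^2}-\frac{\la\nabla\varphi_L,\nabla\eta\ra}\eps\Big)\Big].
\]
With probability at least $1/2$, each of $\|\eta\|_*$, $|\la\nabla\varphi_L,\nabla\eta\ra|$, $\eps|\la\sigma_L,\eta\ra|$ and $|\cT_{E_L}(\eps\eta)|$ is at most $\log L$. Proposition \ref{prop:sph}(iii) then gives $\log\int\cZ\,d\gamma\ge-NJ_L(\varphi_L)-O(L^2)$. Together with \eqref{eq:upper}, this shows that $N^{-1}\log Z_L\to\omega/3$. It also shows that $\varphi\in\cN_r$ with probability at least $1-e^{-c(r)N}$.

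Let $r\le r_0$, and let $\mathcal G_r$ be the event that $\varphi\in\cN_r$ and
\[
\eps\|v\|_*\le r,\qquad y\le rN,\qquad |M(v)+Nw_L'(E(\varphi))|\le CrN .
\]
By Proposition \ref{prop:sph}, translation invariance and Lemma \ref{lem:schatten}(iii), $\bP(\mathcal G_r^c)\le e^{-c(r)N}$. On $\mathcal G_r$ we have $\eps^2|z|^2=gF_L'(E(\varphi))+O(r)=s_L+O(r)$. By Lemma \ref{lem:pert}(ii), for some $x$,
\begin{equation}\label{eq:good}
\|\eps z\psi_\varphi-e^{i\alpha}\tau_xQ_L\|_{H^1}+\|\eps u-e^{i\alpha}\tau_xQ_L\|_*\lesssim r\quad\text{on }\mathcal G_r .
\end{equation}
Since $\|Q_L-Q\|_{H^1}\to0$ and $r$ is arbitrary, item a.\ follows.
\end{proof}

\subsection{The potential is asymptotically Gaussian}

\begin{lemma}\label{lem:mod}
For small fixed $r$, the map $\Theta(x,\zeta)=\tau_x(\varphi_L+\zeta)$ is injective on $\Lambda\times\{\zeta\in\cS_L:\|\zeta\|_*<r\}$. Its image contains $\cN_{cr}$. Its Jacobian does not depend on $x$, and equals a constant times $1+O(\|\zeta\|_*)$.
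\end{lemma}

\begin{proof}
For $\varphi\in\cH_n$, we have $\tau_{-x}\varphi-\varphi_L\in\cS_L$ exactly when $x$ is a critical point of $\Upsilon(x)=-\la\varphi,\tau_xQ_L^2\ra$. Suppose that $\varphi=\varphi_L+\zeta$. By \eqref{eq:pair}, $\nabla\Upsilon(0)=O(\|\zeta\|_*)$ and
\[
\partial_i\partial_j\Upsilon(x)=\la\nabla\partial_i\varphi_L,\nabla\partial_j\varphi_L\ra+O(\|\zeta\|_*+|x|).
\]
This Gram matrix converges to a positive multiple of the identity. So $\Upsilon$ is uniformly convex on a fixed ball around $0$, and has exactly one critical point there, with $|x|\lesssim\|\zeta\|_*$. Since $\|\tau_x\varphi_L-\varphi_L\|_*\lesssim|x|$, the image contains $\cN_{cr}$.

Suppose next that $\Theta(x,\zeta')=\Theta(0,\zeta)$. Comparing ground states gives $\|\tau_x\psi_L-\psi_L\|\lesssim r$. As $\psi_L\to\psi_*$ in $L^2$, the point $x$ lies in the ball above when $r$ is small. Both $0$ and $x$ are critical points, so $x=0$.

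Translations are isometries of $\cH_n$. Hence the Jacobian is a constant times $\det\big(\la\nabla\partial_i(\varphi_L+\zeta),\nabla\partial_j\varphi_L\ra\big)_{ij}$, and \eqref{eq:pair} applies again.
\end{proof}

We fix a small $r$ and condition on $\varphi$ lying in the image of $\Theta$. This changes the law by at most $e^{-cN}$. Write $\varphi=\tau_X(\varphi_L+\eps\eta)$ with $\eta\in\cS_L$. Then $X$ is uniform on $\Lambda$ and independent of $(\eta,\tau_{-X}u)$.

Let $\Gamma_L$ be the Gaussian law on $\cS_L$ with density proportional to
\[
\exp\big(-\tfrac12\fa_L(\eta)+\eps\la\sigma_L,\eta\ra\big).
\]
By Lemma \ref{lem:hess}, its covariance is at most $CV$. Its mean $m_L$ satisfies $\|\nabla m_L\|\lesssim\eps L\|\sigma_L\|\lesssim1$. The linear term, which comes from the Coulomb tail of the soliton, is thus of order one. We will see that it has no local effect.

\begin{proposition}\label{prop:TV}
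The total variation distance between the law of $\eta$ and $\Gamma_L$ tends to zero. Moreover, let $\rho_L\to\rho$ in $L^{6/5}$ be real. Then $\la\rho_L,\eta\ra$ converges in law to a centered Gaussian variable with variance $\la\rho,h\ra$, where $h\in\cS$ solves $\fa(h,\cdot)=\la\rho,\cdot\ra$ on $\cS$.
\end{proposition}

\begin{proof}
Let $\cT=\cT_{E_L}(\eps\eta)$. By \eqref{eq:taylor}, Proposition \ref{prop:sph}(iii) and Lemma \ref{lem:mod}, the density of $\eta$ with respect to $\Gamma_L$ is proportional to
\[
Y=\exp\Big(\tfrac12(\cT-\bE_{\Gamma_L}\cT)+O\big(L^{-1/2}(\log L)^2\|\eta\|_*+\eps\|\eta\|_*^3+e^{-cN}\big)\Big)\one_{\eps\|\eta\|_*<r}.
\]
By \eqref{eq:HS}, $\cT-\bE_{\Gamma_L}\cT$ tends to zero in $\Gamma_L$-probability, and each of its exponential moments stays bounded. By Lemma \ref{lem:schatten}(iii), $\Gamma_L(\|\eta\|_*>t)\le e^{-ct^2}$ for $t\ge C_1\sqrt{\log L}$.

If $\|\eta\|_*\le C_1\sqrt{\log L}$, the error term in $Y$ is $o(1)$. Otherwise it is at most $(Cr+o(1))\|\eta\|_*^2$ on the support of $Y$. So, for small $r$, $Y$ is bounded in $L^2(\Gamma_L)$ and tends to one in probability. Hence $Y\to1$ in $L^1(\Gamma_L)$, which is the first claim.

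Under $\Gamma_L$, the variable $\la\rho_L,\eta\ra$ is Gaussian with mean $\la\rho_L,m_L\ra$ and variance $\la\rho_L,h_L\ra$. Here $m_L,h_L\in\cS_L$ solve
\[
\fa_L(m_L,\cdot)=\eps\la\sigma_L,\cdot\ra,\qquad \fa_L(h_L,\cdot)=\la\rho_L,\cdot\ra\qquad\text{on }\cS_L .
\]
Both sequences are bounded. The functionals $\eps\la\sigma_L,\cdot\ra$ are uniformly bounded on $\cH_n$, and they are $O(1/L)$ on each of the test functions in (W2). By (W1), (W2) and the coercivity of $\fa$, every weak limit of $m_L$ is zero and every weak limit of $h_L$ is $h$.
\end{proof}

\subsection{The two local limits}

In this subsection we apply \eqref{eq:dec} to $\tau_{-X}u$, and $\varphi$ stands for $\varphi_L+\eps\eta$. By Proposition \ref{prop:sph}(ii), we may assume that $\alpha,v,y$ have the product law given $\eta$. By Proposition \ref{prop:TV}, $\|\eta\|_*=O(\sqrt{\log L})$ in probability. In particular $\|R_\varphi-R_L\|\to0$ and $\psi_\varphi\to\psi_*$ in $L^2$, in probability.

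\begin{proof}[Proof of item b]
For $f\in C_c^\infty$,
\[
\la f,u\ra=z\la\tau_{-X}f,\psi_\varphi\ra+e^{i\alpha}\la\tau_{-X}f,v\ra .
\]
Averaging over $X$ alone, for any fixed large $\ell$,
\[
\bE_X\big[|z|^2|\la\tau_{-X}f,\psi_\varphi\ra|^2\one_{|X|>\ell}\big]\le C_f\frac{|z|^2}N\int_{|x|>\ell/2}\psi_\varphi^2 .
\]
Also $|z|^2/N$ is tight and $\bP(|X|\le\ell)\to0$. Letting $L\to\infty$ and then $\ell\to\infty$, we see that the first term tends to zero in probability.

Given $X$ and $\eta$, the second term is a complex Gaussian. By Lemma \ref{lem:pert}(iii), its variance tends to $\la f,(\omega-\Delta)^{-1}f\ra$ in probability. Since this holds for every complex $f$, item b.\ follows.
\end{proof}

\begin{proof}[Proof of item c]
Let $\xi=|z|\psi_\varphi+v-\eps^{-1}Q_L$. We expand $\xi$, compute its limit, and then adjust $X$.

\emph{Step 1: expansion.} Let
\[
U=-\frac{M(v)-\bE[M(v)\mid\eta]}{(\tr R_\varphi^2)^{1/2}} .
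\]
By Proposition \ref{prop:sph}(i), $\tr R_\varphi^2=N(F''(\omega)+o(1))$. Here and below, errors are in probability. The same proposition and Lemma \ref{lem:pert}(ii) give
\begin{align*}
|z|^2&=NF_L'(E(\varphi))+(\tr R_\varphi^2)^{1/2}U+O(L)\\
&=\eps^{-2}s_L+N\eps F_L''(E_L)\la\eta,\psi_L^2\ra+\sqrt{NF''(\omega)}\,U+o(\sqrt N).
\end{align*}
Take the square root and insert the expansion of $\psi_\varphi$. Recalling the definition of $S_L$ and that $\kappa=2/(gF''(\omega))$, we obtain
\begin{equation}\label{eq:xi}
\xi=v+(2\kappa s)^{-1/2}U\psi_L+S_L(Q_L\eta)+o(1),
\end{equation}
with an error that is small in $H^1$. In particular $\|\xi\|_*=O(\sqrt{\log L})$.

\emph{Step 2: the limit.} Condition on $\eta$, and use the eigenbasis in \eqref{eq:chi2}. Put $b_i=\lambda_i/(\tr R_\varphi^2)^{1/2}$, so that $\sum b_i^2=1$ and $\max b_i\to0$. If $f$ has coordinates $f_i$, then
\[
\bE\big[e^{i\,\mathrm{Re}\la f,v\ra+itU}\mid\eta\big]=\prod_i\frac{e^{itb_i}}{1+itb_i}\cdot\exp\Big(-\frac14\sum_i\frac{\lambda_i|f_i|^2}{1+itb_i}\Big).
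\]
For bounded $\|f\|$, this equals $\exp(-t^2/2-\la f,R_\varphi f\ra/4)+o(1)$.

Thus $\mathrm{Re}\,v$, $\mathrm{Im}\,v$, $U$ and $\eta$ are asymptotically independent, when tested against sequences that converge in $L^2$ (in $L^{6/5}$ for $\eta$). The limit of $U$ is standard Gaussian. The limits of $\mathrm{Re}\,v$ and $\mathrm{Im}\,v$ each have covariance $\frac12\cL_-^{-1}$. This identifies the limit of $\mathrm{Im}\,\xi$. The real part of the first two terms of \eqref{eq:xi} has limiting covariance $\frac12S$.

Let $f_L\to f$ in $L^2$ be real. Then $Q_LS_Lf_L\to QSf$ in $L^{6/5}$. By Proposition \ref{prop:TV}, $\la f_L,\mathrm{Re}\,\xi\ra$ converges to a centered Gaussian variable with variance
\[
\tfrac12\la f,Sf\ra+\la QSf,h\ra,\qquad\text{where } h\in\cS\text{ and }\fa(h,\cdot)=\la QSf,\cdot\ra\text{ on }\cS .
\]
Suppose now that $f$ is orthogonal to the $\partial_jQ$. Put $f'=\cL_+^{-1}f$ and $h'=V_\infty(Qf')$. The equation $\cL_+f'=f$ reads $f'=Sf+2SQh'$. Multiplying by $Q$ gives
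\[
-\Delta h'-2QSQh'=QSf .
\]
So $h'-h$ is a combination of the null vectors $\partial_j\varphi_*$ of $\fa$, and $\la QSf,h\ra=\la QSf,h'\ra$. The variance is therefore
\[
\tfrac12\la f,Sf+2SQh'\ra=\tfrac12\la f,\cL_+^{-1}f\ra .
\]

\emph{Step 3: the center.} Choose $b\in\bR^3$ so that $\mathrm{Re}\,\xi+b\cdot\nabla Q_L$ is orthogonal to the $\partial_jQ_L$. By Step 2, $b$ is tight. Set $X_L=X+\eps b$ and $\alpha_L=\alpha$. Then
\[
\Xi_L=\xi(\cdot+\eps b)+b\cdot\nabla Q_L+o(1),
\]
with an error that is small in $H^1$. This gives the bound on $\|\Xi_L\|_*$.

For real $f\in C_c^\infty$, removing the shift in $\xi$ changes the pairing with $f$ by $O(\eps|b|\,\|\xi\|_*)=o(1)$. Moreover,
\[
\la f,\mathrm{Re}\,\xi+b\cdot\nabla Q_L\ra=\la f_L^\perp,\mathrm{Re}\,\xi\ra,
\]
where $f_L^\perp$ is the projection of $f$ onto the orthogonal complement of the $\partial_jQ_L$. These projections converge in $L^2$ to the corresponding projection on $\bR^3$. Step 2 completes the proof.
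\end{proof}

\section{Proof of Theorem \ref{thm:dyn}}\label{sec:dyn}

Let $\cV_n(u)=\eps^2(\Pi_nV|u|^2)u$. Since $V$ annihilates constants and $\sum_{k\neq0}|k|^{-2}h_{k'-k}^{-1}<\infty$, no counterterm is needed. Wick's formula shows that $\cV_n$ converges in $L^2(\PP;H^{-3})$ to a limit $\cV$, which is the nonlinearity in \eqref{eq:nls}. Increasing $n(L)$ if necessary, we assume that the error is at most $e^{-N^2}$.

\begin{rem}\label{rem:exist}
For weak coupling, it is observed in \cite{OOT} that the local theory of Deng, Nahmod and Yue \cite{DNY} yields an invariant flow at the Coulomb order. For all $g<g_c$, Gibbs solutions are obtained by compactness. The proof of Proposition \ref{prop:temper} also applies when $u$ is restricted to the range of $\Pi_m$, since this restriction only decreases $E$, $w_L$, $\chi_\lambda$ and the Schatten norms. So the invariant measures of the Galerkin approximations of \eqref{eq:nls} have densities bounded in $L^{q_0}$, and they converge to $\mu_L$. The argument of \cite{AC,BTT} then applies. Theorem \ref{thm:dyn} does not depend on how the solution is constructed.
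\end{rem}

We need crude moment bounds. Let $Y$ be one of
\[
\|u\|_{C^{-11/20}},\qquad\|H_0u\|_{H^{-3}},\qquad\|\cV(u)\|_{H^{-3}},\qquad\|\cV_n(u)\|_{H^{-3}} .
\]
Scaling to the unit torus and hypercontractivity give $\|Y\|_{L^p(\PP)}\le p^{3/2}L^C$ for $p\ge2$. Applying H\"older's inequality and \eqref{eq:Lq} to $Y^N$, we get
\begin{equation}\label{eq:mom}
\|Y\|_{L^N(\mu_L)}\le L^{C'}.
\end{equation}
The same holds under $\mu_{L,n}$.

\begin{proof}[Proof of item a]
Bernstein's inequality gives $\|f\|_*\lesssim\|f\|_{C^{-11/20}}^{79/80}\|f\|_{H^{-3}}^{1/80}$. By the equation and \eqref{eq:mom},
\[
\bE\|u(t)-u(t')\|_*^{160}\le L^C|t-t'|^2 .
\]
By Kolmogorov's chaining argument, the oscillation of $\eps u$ in $\|\cdot\|_*$ over an interval of length $\tau$ exceeds $\delta/2$ with probability at most $C_\delta L^C\tau^2$.

Let $c$ be the constant in Theorem \ref{thm:main}a.\ for $\delta/2$. Cover $[-e^{cN/4},e^{cN/4}]$ by intervals of length $\tau=e^{-cN/2}$, and apply that theorem at their endpoints. The probability of any failure is at most
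\[
Ce^{3cN/4}\big(e^{-cN}+C_\delta L^Ce^{-cN}\big)\le e^{-cN/5}.\qedhere
\]
\end{proof}

For item b., let $\cO_L$ be the orbit of $Q_L$ under translations and phase rotations. Let $q(u)\in\cO_L$ be a measurable choice of a point closest to $\eps u$ in $\|\cdot\|_*$. We will use the following property of the orbit:
\begin{equation}\label{eq:rigid}
q_L,q_L'\in\cO_L,\quad\|q_L-q_L'\|_{C^{-5}}\to0\qquad\Longrightarrow\qquad\|q_L-q_L'\|_{H^2}\to0 .
\end{equation}
To see this, reduce to $q_L=Q_L$. Then $q'_L\to Q$ as distributions, which forces the translation and the phase of $q_L'$ to tend to zero.

\begin{lemma}\label{lem:force}
Under $\mu_L$, we have $\bE\|\eps u-q(u)\|_*\to0$ and
\[
\bE\|\eps\cV(u)-(H_0+E_L)q(u)\|_{H^{-3}}\to0 .
\]
\end{lemma}

\begin{proof}
The first limit follows from Theorem \ref{thm:main}a.\ and \eqref{eq:mom}. For the second, we may replace $\cV$ by $\cV_n$ and work under the joint law \eqref{eq:joint}. Given $u$, the potential is $\varphi=\eps^2\Pi_nV|u|^2+\eps\eta'$, where $\eta'$ is an independent standard Gaussian vector in $\cH_n$. Hence
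\[
\cV_n(u)=\bE[\varphi u\mid u].
\]
By Jensen's inequality, it suffices to bound $\bE\|\eps\varphi u-(H_0+E_L)q(u)\|_{H^{-3}}$.

We have $\varphi u=\cV_n(u)+\eps\eta'u$ and $\bE[\|\eta'u\|_{H^{-3}}^2\mid u]\le L^C\|u\|_{H^{-1}}^2$. So the second moment of $\|\varphi u\|_{H^{-3}}$ is polynomial in $L$. The complement of the event $\mathcal G_r$ of Section \ref{sec:conc} therefore contributes $o(1)$.

On $\mathcal G_r$, the eigenvalue equation gives
\[
\eps\varphi u=(H_0+E(\varphi))\,\eps z\psi_\varphi+e^{i\alpha}\eps\varphi v .
\]
By \eqref{eq:good} and \eqref{eq:rigid}, the first term differs from $(H_0+E_L)q(u)$ in $H^{-1}$ by an amount that tends to zero as $L\to\infty$ and then $r\to0$. For the second term, Proposition \ref{prop:sph}(ii), Lemma \ref{lem:schatten}(i) and \eqref{eq:Hm1} give, for $\varphi\in\cN_r$,
\[
\eps^2\,\bE\big[\|\varphi v\|_{H^{-3}}^2\mid\varphi\big]\lesssim\eps^2\|G_1\varphi G_1^{1/2}\|_{\fS_2}^2\lesssim\eps^2(L+Nr^2)\lesssim L^{-2}+r^2 .
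\]
Letting $r\to0$ proves the lemma.
\end{proof}

\begin{proof}[Proof of item b]
Let $w(t)=\eps u(t)$ and $q_t=q(u(t))$. Each $u(t)$ has law $\mu_L$, so Lemma \ref{lem:force} gives
\begin{equation}\label{eq:w}
i\partial_tw=H_0(w-q_t)-E_Lq_t+e(t),\qquad\bE\int_{-T}^T\big(\|e(t)\|_{H^{-3}}+\|w(t)-q_t\|_*\big)dt\to0 .
\end{equation}

We first read this equation in $C^{-5}$, where the radiation is negligible. It becomes $i\partial_tw=-E_Lw+e'$, with $\bE\int_{-T}^T\|e'\|_{C^{-5}}dt\to0$. So $w(t)-e^{iE_Lt}w(0)\to0$ in $C^{-5}$, in probability. For each $t$, the same is then true of $q_t-e^{iE_Lt}q_0$. By \eqref{eq:rigid} and bounded convergence,
\[
\bE\int_{-T}^T\|q_t-e^{iE_Lt}q_0\|_{H^2}\,dt\to0 .
\]

We now read \eqref{eq:w} in $H^{-3}$. The function $\varrho(t)=w(t)-e^{iE_Lt}q_0$ satisfies
\[
i\partial_t\varrho=H_0\varrho+(H_0+E_L)\big(e^{iE_Lt}q_0-q_t\big)+e(t).
\]
Since $e^{-itH_0}$ is an isometry of $H^{-3}$, Duhamel's formula gives
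\[
\sup_{|t|\le T}\|\varrho(t)-e^{-itH_0}\varrho(0)\|_{H^{-3}}\to0
\]
in probability. Replacing $E_L$ by $\omega$ and $Q_L$ by $Q$ costs $o(1)$, and the proof is complete.
\end{proof}

\section{Future work and open questions}

\begin{enumerate}
\item \textbf{The endpoint.} Both $\omega$ and $\kappa$ diverge as $g\uparrow g_c$, and our estimates are not uniform in that limit. It would be interesting to describe the window around $g_c$.
\item \textbf{Motion of the soliton.} Theorem \ref{thm:dyn}a.\ keeps a soliton present for exponentially long times, but does not follow its center. We expect the center to move with a velocity of order $N^{-1/2}$, and eventually to diffuse through scattering with the radiation. We also expect $\Xi_L$ to evolve, on bounded time intervals, by the equation linearized at $Q$.
\item \textbf{Other interactions.} The auxiliary potential is available for any positive definite quartic interaction, including the lattice model of \cite{DKK,KR} at $p=4$. Our use of the Coulomb kernel relies on its scaling and on the uniqueness and nondegeneracy of its soliton. For short range kernels in dimension three, we expect the three phases of \cite{KR} to appear in the continuum.
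\end{enumerate}

\end{document}
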